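# Maps without Regular Points and their Homotopy Classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We call a Lipschitz map into an $n$-manifold singular if its differential has rank less than $n$ almost everywhere. We determine the topology of singular maps, for sources of arbitrary dimension and all $n\geq 3$. A map $\partial X\to S^{n-1}$ has a singular extension $X\to\mathbb R^n$ if and only if it extends continuously to the suspension $\Sigma K(\mathbb Z,n-2)$. The same space decides which homotopy classes of maps between closed manifolds contain a singular map. Further, a continuous map is a uniform limit of singular $C^1$ maps if and only if it annihilates the fundamental class of every ball in the target. This solves the case $k=n$ of Guth's problem on maps $S^m\to S^n$ of rank less than $k$, and it characterizes the rank-essential homotopy groups of Hajłasz, Schikorra and Tyson. The obstruction is the descent datum of a flat higher parallel transport.

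**Keywords:** Sard's theorem, thin homotopy, parallel transport, descent

**MSC 2020:** Primary 58C25; Secondary 55Q25, 55S36, 53C08

**Contents**

1. Introduction
2. Foundations
3. Transport Cocycles
4. Descent Data Produce Singular Maps
5. The Topology of Singular Maps
6. Maps between Spheres

## 1 Introduction

Sard proved that almost every value of a sufficiently differentiable map is regular [Sa]. Hence a smooth map to $S^n$ whose differential nowhere has rank $n$ omits a point and is null-homotopic. For $C^1$ maps the argument breaks down: Kaufman found a $C^1$ surjection from a cube onto a square whose differential has rank at most one [Ka]. Following his terminology, we call a Lipschitz map into an $n$-manifold *singular* if its differential has rank less than $n$ almost everywhere.

Two questions have directed attention to the topology of these maps. Guth asked what the bound $\operatorname{rank} dF<k$ implies about the homotopy class of a $C^1$ map $F:S^m\to S^n$ [Gu, Section 13]. For $k=n$ this asks how much of the above consequence of Sard's theorem survives. Hajłasz, Schikorra and Tyson were led from the Heisenberg groups to a relative version [HST]: which maps $S^m\to S^{n-1}$ extend to singular maps $D^{m+1}\to\mathbb R^n$? We call such maps *fillable*. The group $\pi_m(S^{n-1})$ is *rank-essential* if it has an element that is not fillable.

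The known answers are partial. Maps of non-zero degree or Hopf invariant are not fillable [HST]. Singular maps $S^4\to S^3$ are null-homotopic, as are singular maps $S^3\to S^2$; see [Gu, Proposition 13.4] and [GHP]. In the other direction, Wenger and Young filled all maps with $m\geq n$ whose Hilton–Hopf invariants vanish [WY]. Goldstein, Hajłasz and Pankka made this construction $C^1$ in the stable range, and obtained essential singular $C^1$ maps $S^{n+1}\to S^n$ for $n\geq4$ [GHP].

Here we give a condition that is both necessary and sufficient. It holds in all dimensions, and for arbitrary compact manifolds in place of spheres.

Our construction has a parallel in the work of Schreiber and Waldorf [SW]. They describe a gerbe with connection by its parallel transport along surfaces, which is invariant under *thin* homotopies, that is, homotopies of rank at most two. Local trivializations of the transport then differ on overlaps by a transport of one dimension less. This descent datum allows one to reconstruct the geometric object. Our argument resembles an integer-valued version of that scheme, although no theorem of [SW] enters the proofs.

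Consider first a singular map $f:X\to\mathbb R^2$. To a path in $X$ assign the intersection number of its image with a generic ray. Since $f$ turns every homotopy of paths into a thin one, this transport is flat. It defines a class in $H^1(X)$, and so a map $X\to S^1$ that extends the boundary values $f/|f|$ up to homotopy.

For $f:X\to\mathbb R^n$ the same rule gives a flat transport along $(n-1)$-dimensional membranes, and thus a map to $K(\mathbb Z,n-1)$. This is too weak an invariant: the Hopf map $S^3\to S^2$ becomes trivial in $K(\mathbb Z,2)$, but it is not fillable. In Section 3 we compare the transports of many rays. We find that one of them can be trivialized over *two* open sets that cover $X$. Its descent datum is a class of degree $n-2$ on the overlap, and such data define maps to
$$\Sigma K(\mathbb Z,n-2)\supseteq S^{n-1}.$$
In Section 4 we show, conversely, that every such descent datum produces a singular $C^1$ map. For this we extend the self-similar construction of [Ka, WY, GHP] from a single cell to all cells of the suspension.

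In Section 5 we combine both directions. For $n\geq3$ the results are as follows.

(i) A Lipschitz map $\partial X\to S^{n-1}$ has a singular extension $X\to\mathbb R^n$ if and only if it has a continuous extension $X\to\Sigma K(\mathbb Z,n-2)$ (Theorem 5.1.1).

(ii) Let $Y$ be a closed connected $n$-manifold, and let $T(Y)$ be obtained by replacing a ball in $Y$ with $\Sigma K(\mathbb Z,n-2)$. A map $X\to Y$ is homotopic to a singular map if and only if it lifts to $T(Y)$ up to homotopy (Theorem 5.2.1).

(iii) A continuous map $f:X\to Y$ is a uniform limit of singular maps if and only if
$$f^*:H^n_c(U;\mathbb Z)\to H^n_c(f^{-1}U;\mathbb Z)$$
vanishes for every coordinate ball $U\subseteq Y$ (Theorem 5.3.1).

In each statement the answers for Lipschitz maps and for $C^1$ maps are the same.

In Section 6 we evaluate the criteria for spheres. No non-zero element of any group $\pi_m(S^2)$ is fillable, and every singular map to $S^3$ is null-homotopic. In $\pi_m(S^r)$ with $r<m\leq 3r-3$ the classical Hopf invariant is the only obstruction, so the condition of Wenger and Young is not necessary. Just beyond this range, $\pi_{10}(S^4)$ contains a torsion class that is not fillable.

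## 2 Foundations

Throughout, $n\geq 3$ and $r:=n-1$. Manifolds are smooth, and cohomology has integer coefficients unless stated otherwise. A *coordinate ball* is an open subset diffeomorphic to $\mathbb R^n$.

We fix a CW model
$$K=K(\mathbb Z,r-1)$$
obtained from $S^{r-1}$ by attaching cells of dimension at least $r+1$. Thus $\Sigma K$ is obtained from $S^r$ by attaching cells of dimension **at least $n+1$**. For $n=3$ we take $K=S^1$. Reduced and unreduced suspension give homotopy equivalent pairs $(\Sigma K,S^r)$, and we use whichever is convenient.

### 2.1 Localization in the Target

The following lemma reduces the construction of singular maps to a problem near finitely many points of the target.

**Lemma 2.1.1.** *Let $Y$ be a closed Riemannian $n$-manifold and let $\epsilon>0$. There is a finite set $F\subseteq Y$ with the following property. For every open neighborhood $O$ of $F$ there is a smooth map $q:Y\to Y$, $\epsilon$-close to the identity, with $\operatorname{rank}dq<n$ outside $O$.*

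Proof. Embed $Y$ in a Euclidean space, choose a fine triangulation, and let $F$ be the set of barycenters of the $n$-simplices. Radial expansion gives a continuous map $q_0:Y\to Y$ that preserves each simplex and sends $Y\setminus O$ into the $(n-1)$-skeleton. Let $(\varphi_v)$ be a smooth partition of unity subordinate to the preimages under $q_0$ of the open stars of the vertices $v$. Let $q(y)$ be the point of $Y$ nearest to $\sum_v\varphi_v(y)v$. If the triangulation is fine enough, $q$ is smooth and $\epsilon$-close to the identity.

At a point outside $O$, at most $n$ of the $\varphi_v$ are non-zero. The others have a minimum there, so their differentials vanish. Since $\sum_v d\varphi_v=0$, the rank of $dq$ is at most $n-1$. □

### 2.2 Smooth Cell Complexes

We need to speak of $C^1$ maps on a cell complex. As is done for path spaces in [SW], we specify a class of *plots*.

Let $G\subseteq\mathbb R^n$ be a finite union of closed faces of a cubical grid. A plot of $G$ is a smooth map from a manifold to $\mathbb R^n$ with values in $G$. Suppose that plots of a space $Z'$ have been defined, and that $a:S^{k-1}\to Z'$ is a plot. Put $Z=Z'\cup_aD^k$, and extend the characteristic map to
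$$\Phi:\mathbb R^k\to Z,\qquad \Phi(x)=a(x/|x|)\quad\text{for }|x|\geq1 .$$
A plot of $Z$ is a map that is locally a plot of $Z'$, or locally of the form $\Phi\circ v$ with $v$ smooth. By the formula for $\Phi$, a plot of $Z$ with values in $Z'$ is a plot of $Z'$.

**Definition 2.2.1.** A *smooth cell complex over $G$* is obtained from $G$ by finitely many such steps, each cell being attached to the union of $G$ and the cells of lower dimension. We write $Z^k$ for the union of $G$ and the cells of dimension at most $k$.

Whitney's approximation theorem carries over to these complexes.

**Lemma 2.2.2.** *Let $M$ be a manifold without boundary. Let $u:M\to Z$ be continuous, and a plot on an open neighborhood $V$ of a closed set $C$. Then $u$ is homotopic relative to $C$ to a plot.*

Proof. Choose a smooth function $t:M\to[0,1]$ that is $0$ near $C$ and $1$ near $M\setminus V$. We use induction on the number of cells.

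Suppose $Z=G$. Let $\chi:\mathbb R^n\to\mathbb R^n$ apply to each coordinate a smooth monotone function that fixes the grid values and is constant near them. Then $\chi$ maps a neighborhood of $G$ into $G$, and $\chi_s:=(1-s)\mathrm{id}+s\chi$ preserves $G$. Choose a smooth map $u':M\to\mathbb R^n$ that is uniformly close to $u$ and equal to $u$ where $t<1$. Then $x\mapsto\chi_{t(x)}(u'(x))$ is a plot. The homotopy is $\chi_{st}(u)$, followed by $\chi_t((1-s)u+su')$.

Now let $Z=Z'\cup e$. Over the open cell $e$ we have $u=\Phi\circ v$. After a small homotopy supported where $|v|\leq3/4$ and constant near $C$, we may assume that $u$ is a plot on $V':=V\cup\{|v|<1/2\}$.

Define $\kappa_s:Z\to Z$ as the identity on $Z'$ and by $\kappa_s(\Phi(x))=\Phi((1+3s)x)$. The map $u_1(x):=\kappa_{t(x)}(u(x))$ is homotopic to $u$ relative to $C$, and is a plot on $V'$. It sends the open set
$$O:=\operatorname{int}\{t=1\}\setminus\{|v|\leq 1/4\}$$
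into $Z'$. We have $O\cup V'=M$ and $O\cap C=\emptyset$. Choose a closed neighborhood $C'\subseteq V'$ of $M\setminus O$, and apply the induction hypothesis to $u_1|_O$ relative to $C'\cap O$. □

In particular, the attaching maps of a finite relative CW complex over $G$ can successively be replaced by plots. This changes the complex by a filtration-preserving homotopy equivalence relative to $G$, which is the identity on relative cellular chains.

## 3 Transport Cocycles

In this section we pass from singular maps to descent data. Section 3.1 isolates the only analytic fact that is needed. Section 3.2 is purely topological.

### 3.1 Cohomologically Singular Maps

Let $X$ be a compact manifold, $Y$ an $n$-manifold without boundary, and $f:X\to Y$ a continuous map. Let $O\subseteq Y$ be open and disjoint from $f(\partial X)$.

**Definition 3.1.1.** The map $f$ is *cohomologically singular over $O$* if $f^*:H^n_c(U)\to H^n_c(f^{-1}U)$ vanishes for every coordinate ball $U\subseteq O$. If $X$ is closed and $O=Y$, we omit the reference to $O$.

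**Lemma 3.1.2.** *A singular Lipschitz map is cohomologically singular over $O$.*

Proof. Let $U\subseteq O$ be a coordinate ball and $B\subseteq U$ a closed ball. Choose a smooth triangulation of $X$ whose simplices are small compared with the distance from $f^{-1}B$ to $X\setminus f^{-1}U$.

We first move the triangulation into general position. Choose vector fields $\xi_1,\dots,\xi_l$, supported in the interior of $X$, that span the tangent spaces near $f^{-1}B$. Let $\psi_v$ be the time-one flow of $\sum v_j\xi_j$. For an $n$-simplex $\sigma$ and small $v$, the map $(v,x)\mapsto\psi_v(\sigma(x))$ is a submersion near the preimage of $f^{-1}B$. By Fubini's theorem and the chain rule, for almost every small $v$ the Jacobian of $f\psi_v\sigma$ vanishes almost everywhere on the preimage of $B$. Move the triangulation by a $\psi_v$ for which this holds for all $\sigma$. By the area formula, some point $p\in B$ is not in the image of the $n$-skeleton $X^{(n)}$.

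Let $X'$ be the union of the closed simplices that miss $f^{-1}B$. The generator of $H^n(Y,Y\setminus p)$ pulls back to a class in $H^n(X,X')$. Its restriction to $H^n(X^{(n)}\cup X',X')$ is zero, because $f(X^{(n)}\cup X')$ misses $p$. This restriction is injective, so the class is zero. Its image under
$$H^n(X,X')=H^n_c(X\setminus X')\to H^n_c(f^{-1}U)$$
is the pullback of a generator of $H^n_c(U)$. □

**Lemma 3.1.3.** *If $X$ is closed, a uniform limit $f$ of cohomologically singular maps $f_j$ is cohomologically singular.*

Proof. Let $U$ be a coordinate ball with center $p$, and let $U'$ be a concentric ball with compact closure in $U$. For large $j$ we have $f_j^{-1}U'\subseteq f^{-1}U$. Moreover, during the geodesic homotopy from $f_j$ to $f$ the preimage of $p$ stays in a compact subset of $f^{-1}U$. Hence the pullback of the generator of $H^n_c(U)$ along $f$ is the extension by zero of the pullback of the generator of $H^n_c(U')$ along $f_j$. The latter vanishes. □

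### 3.2 From Transport to Descent Data

**Proposition 3.2.1.** *Let $X$ be a compact manifold with boundary $A$, and let $f:X\to\mathbb R^n$ be continuous. Suppose that $f$ is cohomologically singular over an open ball $U$ that is centered at $0$ and disjoint from $f(A)$. Then $f/|f|:A\to S^r$ extends to a continuous map $X\to\Sigma K$.*

We prepare the proof with a construction and a lemma. We use singular cochains modulo those that vanish locally. Such cochains have well-defined supports, and they compute ordinary, relative and compactly supported cohomology [Br, Chapter III].

Rescale so that $U$ is the unit ball, and write
$$f=(g,h):X\to\mathbb R^r\times\mathbb R .$$
We call the last coordinate the height. Choose points $p_i=(0,t_i)\in U$ with $t_1<t_2<\cdots$. Choose balls $U_i\subseteq U$ centered at $p_i$ so small that, for every $j$, some open interval $I_j$ lies between the heights occurring in $U_j$ and those occurring in $U_{j+1}$. Put
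$$X_j:=h^{-1}(I_j)\qquad\text{and}\qquad A_j:=A\cap X_j .$$
Then $X_j$ is a manifold with boundary $A_j$. Since $f(A)$ misses $U$, the map $g$ has no zero on $A_j$.

Let $\theta$ be the pullback to $\mathbb R^n$ of a cocycle representing the generator of $H^r(\mathbb R^r,\mathbb R^r\setminus0)$. It is supported on the vertical axis. Regard the indicator function $\chi_i$ of $\mathbb R^r\times(t_i,\infty)$ as a $0$-cochain, and set
$$\omega_i:=\chi_i\smile\theta .$$
This cochain counts intersections with the vertical ray that starts at $p_i$. Its coboundary $\delta\chi_i\smile\theta$ is supported at $p_i$, and plays the role of the curvature.

By hypothesis, $f^*\delta\omega_i=\delta b_i$ for a cochain $b_i$ with compact support in $f^{-1}U_i$. We call
$$\tau_i:=f^*\omega_i-b_i$$
the $i$-th *transport cocycle* of $f$. By construction,
$$\tau_i|_{X_j}=\begin{cases}f^*\theta&\text{if } i\leq j,\\ 0&\text{if } i>j.\end{cases}\tag{3.2.1}$$

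**Lemma 3.2.2.** *For some $j$, the class of $f^*\theta$ in $H^r(X_j,A_j)$ is zero.*

Proof. The cochain $\omega_1-\omega_i$ is supported on the segment from $p_1$ to $p_i$. Hence $\tau_1-\tau_i$ is supported in $f^{-1}U$, and defines a class $s_i\in H^r(X,A)$. This group is finitely generated, so the ascending chain of subgroups $\langle s_1,\dots,s_j\rangle$ becomes stationary. Thus for some $j$ there are integers $a_i$ with
$$s_{j+1}=a_1s_1+\dots+a_js_j .\tag{3.2.2}$$
Restrict this equation to $(X_j,A_j)$. By (3.2.1), the left side becomes $[f^*\theta]$ and the right side becomes zero. □

Proof of Proposition 3.2.1. Take $j$ as in the lemma. The map $g/|g|:A_j\to S^{r-1}\subseteq K$ represents a class in $H^{r-1}(A_j)$. Its coboundary in $H^r(X_j,A_j)$ is $\pm[f^*\theta]=0$. Therefore the map extends to
$$\gamma:X_j\to K .$$
View $\Sigma K$ as a quotient of $K\times[-1,1]$. Let $\varphi:\mathbb R\to[-1,1]$ be continuous, equal to $-1$ below and to $1$ above some compact subinterval of $I_j$. The formula
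$$u(x):=[\gamma(x),\varphi(h(x))]$$
defines a continuous map $X\to\Sigma K$, where the points outside $X_j$ go to the two poles.

On $A$ we have $u=c\circ f$, where $c:\mathbb R^n\setminus U\to S^r$ is given by $c(y,t)=[y/|y|,\varphi(t)]$. On the unit sphere, $c$ is homotopic to the identity by linear interpolation between $\varphi(t)$ and $t$. Hence $c$ is homotopic to the radial projection, and $u|_A\simeq f/|f|$. The homotopy extension property finishes the proof. □

**Remark 3.2.3.** Cover $X$ by $X_-=\{h<\sup I_j\}$ and $X_+=\{h>\inf I_j\}$. The transport $\tau_{j+1}$ vanishes on $X_-$. By (3.2.2), it is cohomologous on $X_+$ to $f^*\theta$, which is exact. The map $\gamma$ records the difference of these two trivializations. For $n=3$ this is a discrete form of the observation in [SW] that the transition datum of a transport 2-functor is a transport functor.

## 4 Descent Data Produce Singular Maps

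This section is devoted to the following converse of Proposition 3.2.1.

**Proposition 4.0.1.** *Let $X$ be a compact manifold, and let $f:X\to\mathbb R^n$ be smooth with $0\notin f(\partial X)$. Suppose that $f/|f|:\partial X\to S^r$ extends to a map $X\to\Sigma K$. Then there are a $C^1$ map $f':X\to\mathbb R^n$, equal to $f$ near $\partial X$, and an open neighborhood $O$ of $0$, such that $\operatorname{rank}df'<n$ on $f'^{-1}(O)$.*

The proof uses two properties of $\Sigma K$. It is a suspension, so that maps out of it can be added. Its cells outside $S^r$ have dimension greater than $n$, so that each has room for many small copies of itself.

### 4.1 Subdivision

Let $Q=[-1,1]^n$, and identify $S^r$ radially with $\partial Q$. Let $K'\subseteq K$ be a finite subcomplex containing $S^{r-1}$, and let $W$ be the reduced suspension of $K'$. We regard $W$ as a complex over $\partial Q$.

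Divide $Q$ into $N^n$ equal subcubes. Let $\lambda_i$ be the homothety of ratio $1/N$ that maps $Q$ onto the $i$-th of them, and let $G:=\bigcup_i\lambda_i(\partial Q)$. Glue one copy of $W$ to $G$ along each map $\lambda_i|_{\partial Q}$. This gives a complex $W_N$ over $G$, with inclusions $\iota_i:W\to W_N$. The grid $G$ is $(r-1)$-connected and $r\geq2$, so all the spaces $W_N^k$ are simply connected.

**Definition 4.1.1.** A *subdivision map* is a filtration-preserving map $\sigma:W\to W_N$ that extends the inclusion $\partial Q\subseteq G$, and that sends every cell $e$ to $\sum_i\iota_i(e)$ in the cellular chain complex of $(W_N,G)$.

**Lemma 4.1.2.** *Subdivision maps exist for every $N$.*

Proof. Since $G$ is connected, the homotopy extension property provides filtration-preserving homotopies from the $\iota_i$ to maps that agree on the base point. Add these maps using the suspension coordinate. The sum preserves the filtration and has the required effect on cellular chains.

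Its restriction to $\partial Q$ represents $\sum_i[\lambda_i(\partial Q)]=[\partial Q]$ in $H_r(G)\cong\pi_r(G)$. Hence the restriction is homotopic within $G$ to the inclusion. Extend this homotopy, skeleton by skeleton, to a filtration-preserving homotopy on $W$. □

From now on we replace $W$ by a smooth cell complex as in Section 2.2, and change $W_N$ accordingly. Lemma 4.1.2 remains valid.

Write $B_s\subseteq\mathbb R^k$ for the closed ball of radius $s$ about $0$. Every cell of $W$ has dimension $k>n$. We can therefore fix $N$ so large that, for each such $k$, there are $N^n$ homotheties $\mu_i$ of $\mathbb R^k$ of ratio $2/N$ for which the balls $\mu_i(B_2)$ are pairwise disjoint and lie in the interior of $B_1$. Put
$$P:=\mathbb R^k\setminus\bigcup_i\mu_i(\operatorname{int}B_1).$$

**Lemma 4.1.3.** *There is a subdivision map $\sigma$ such that, for every $k$-cell with characteristic map $\Phi$:*

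*(a) $\sigma\circ\Phi\circ\mu_i=\iota_i\circ\Phi$ on $B_2$, for all $i$;*

*(b) $\sigma\circ\Phi$ is a plot, and it maps $P$ into $W_N^{k-1}$.*

Proof. We deform a given subdivision map by induction on $k$. Suppose the claim holds below dimension $k$. Then $\sigma$ takes plots of $W^{k-1}$ to plots. Let $e$ be a $k$-cell.

Choose pairwise disjoint closed balls in $\operatorname{int}B_1$ that are concentric with the $\mu_i(B_2)$ and slightly larger. On them consider the maps $\iota_i\Phi\mu_i^{-1}$, which send the boundary spheres into $W_N^{k-1}$. The closure of the rest of $B_1$ retracts onto the union of these spheres and a tree of arcs joining them. Since $W_N^{k-1}$ is connected, the maps extend to
$$\beta:(B_1,\partial B_1)\to(W_N^k,W_N^{k-1}),$$
sending the rest of $B_1$ into $W_N^{k-1}$.

Both $\beta$ and $\sigma\Phi|_{B_1}$ represent $\sum_i\iota_i(e)$ in relative homology. By the relative Hurewicz theorem they are homotopic as maps of pairs. Insert the boundary homotopy into a thin collar of $\partial B_1$. This changes $\beta$ only in that collar, where it still has values in $W_N^{k-1}$, and makes it homotopic to $\sigma\Phi|_{B_1}$ relative to $\partial B_1$. We may take $\beta$ radially constant near $\partial B_1$, and extend it radially to $\mathbb R^k$.

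Now $\beta$ is a plot near the set $\{|x|\geq1\}\cup\bigcup_i\mu_i(B_2)$. Apply Lemma 2.2.2 to $\beta:\operatorname{int}P\to W_N^{k-1}$, relative to that set. The result satisfies (a) and (b).

We have deformed $\sigma$ on $e$, within $W_N^k$ and relative to the boundary. Do this for all $k$-cells, and extend to a filtration-preserving homotopy on $W$. Such a homotopy does not change the map on cellular chains. □

### 4.2 The Self-Similar Projection

**Lemma 4.2.1.** *There is a continuous map $\rho:W\to Q$, equal to the identity on $\partial Q$, such that for every plot $u$ of $W$ the map $\rho\circ u$ is $C^1$ and has rank less than $n$ everywhere.*

Proof. A smooth map with values in $G$ has rank less than $n$, because $G$ has empty interior. So it suffices to obtain the claim for the characteristic maps.

Any $\rho$ determines a map $\rho_N:W_N\to Q$, which is the inclusion on $G$ and satisfies $\rho_N\circ\iota_i=\lambda_i\circ\rho$. We construct $\rho$ by induction over the skeleta, together with the identity
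$$\rho=\rho_N\circ\sigma .\tag{4.2.1}$$
This identity holds on $\partial Q$. Suppose $\rho$ has been constructed on $W^{k-1}$, and consider a $k$-cell with attaching map $a$ and characteristic map $\Phi$.

By Lemma 4.1.3 (b), the map
$$p:=\rho_N\circ\sigma\circ\Phi:P\to Q$$
is already defined. It is $C^1$ and of rank less than $n$ on $\operatorname{int}P$. By (4.2.1) we have $p(x)=\rho(a(x/|x|))$ for $|x|\geq1$. By Lemma 4.1.3 (a),
$$p(\mu_i(x))=\lambda_i(p(x))\qquad\text{for }1\leq|x|\leq2.\tag{4.2.2}$$
These two formulas show in particular that $dp$ is bounded, say by $L$.

For a word $w=i_1\dots i_l$ write $\mu_w=\mu_{i_1}\circ\dots\circ\mu_{i_l}$, and define $\lambda_w$ in the same way. Let
$$C:=\bigcap_l\ \bigcup_{|w|=l}\mu_w(B_1).$$
Define $H:\mathbb R^k\setminus C\to Q$ by $H=p$ on $P$, and by
$$H\circ\mu_w=\lambda_w\circ p\qquad\text{on }P\cap B_2$$
for all words $w$. These pieces overlap only in the shells $\mu_{wi}(B_2\setminus\operatorname{int}B_1)$, and there the formulas agree by (4.2.2). The interiors of the pieces cover $\mathbb R^k\setminus C$. So $H$ is $C^1$ and of rank less than $n$ on that set. On the piece belonging to $w$ we have
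$$|dH|\leq 2^{-|w|}L.\tag{4.2.3}$$

A point $x\in C$ corresponds to an infinite word. Let $H(x)$ be the common point of the cubes $\lambda_w(Q)$, where $w$ runs through the initial segments of that word. Then $H(\mu_w(B_1))\subseteq\lambda_w(Q)$ for all $w$.

Let $y\neq x$ be a point of $B_1$. Let $w$ be the longest initial segment with $y\in\mu_w(B_1)$, let $l=|w|$, and let $i,j$ be the next two letters. Then $x\in\mu_{wij}(B_1)$, while $y\notin\mu_{wij}(B_2)$. Therefore
$$|x-y|\geq(2/N)^{l+2}\qquad\text{and}\qquad|H(x)-H(y)|\leq N^{-l}\operatorname{diam}Q .$$
The difference quotient is thus $O(2^{-l})$, and $l\to\infty$ as $y\to x$. So $H$ is differentiable at $x$ with $dH_x=0$. By (4.2.3), $dH$ is continuous at $x$.

Define $\rho$ on the cell by $\rho\circ\Phi=H$. This agrees with the given values for $|x|\geq1$. Identity (4.2.1) holds on $\Phi(P)$ by the definition of $p$. It holds on $\Phi(\mu_i(B_1))$ by Lemma 4.1.3 (a), because $H\circ\mu_i=\lambda_i\circ H$ on $B_1$. □

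Proof of Proposition 4.0.1. The given extension has compact image, so it lies in $\Sigma K'$ for some finite $K'$. We obtain a map $u:X\to W$ whose boundary values lie in $\partial Q$ and are homotopic to $f|_{\partial X}$ in $\mathbb R^n\setminus0$. By Lemma 2.2.2, applied first to $\partial X$ and then to the interior, we may assume that $u$ is a plot, and that on a collar $\partial X\times[0,2]$ it is independent of the second coordinate.

Put $f':=\rho\circ u$ outside $\partial X\times[0,1]$. On $\partial X\times[0,1]$ let $f'$ be a smooth map to $\mathbb R^n\setminus0$ that equals $f$ near $\partial X\times\{0\}$ and $\rho\circ u$ near $\partial X\times\{1\}$. Take for $O$ the complement of $f'(\partial X\times[0,1])$. □

## 5 The Topology of Singular Maps

We now deduce the three results announced in the introduction.

### 5.1 Extensions

**Theorem 5.1.1.** *Let $X$ be a compact manifold, let $n\geq 3$, and let $\alpha:\partial X\to S^{n-1}$ be Lipschitz. The following are equivalent:*

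*(a) $\alpha$ extends to a singular Lipschitz map $X\to\mathbb R^n$;*

*(b) $\alpha$ extends to a continuous map $X\to\Sigma K(\mathbb Z,n-2)$.*

*If these hold and $\alpha$ is $C^1$, the extension in (a) can be chosen $C^1$.*

Proof. Lemma 3.1.2 and Proposition 3.2.1 show that (a) implies (b).

Assume (b). Approximate $\alpha$ by a smooth map $\alpha':\partial X\to S^r$. Extend $\alpha'$ to a smooth map $f:X\to\mathbb R^n$ that is independent of the collar coordinate near $\partial X$, and take $f'$ and $O$ from Proposition 4.0.1. Let $\psi:\mathbb R^n\to\mathbb R^n$ be smooth and equal to $x/|x|$ outside a small closed ball about $0$ contained in $O$. Then $\psi\circ f'$ is a singular $C^1$ extension of $\alpha'$.

In an additional collar, join $\alpha'$ to $\alpha$ by normalized linear interpolation with a smooth cutoff. This homotopy is as regular as $\alpha$, and it is singular because it has values in $S^r$. □

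### 5.2 Homotopy Classes

Let $Y$ be a closed connected $n$-manifold. Let $B$ be the closed unit ball of a chart $\mathbb R^n\subseteq Y$, and put
$$T(Y):=(Y\setminus\operatorname{int}B)\cup_{S^r}\Sigma K .$$
Let $\pi:T(Y)\to Y$ be the identity on the first piece, and let it map $\Sigma K$ into $B$. This determines $\pi$ up to homotopy. The construction resembles the Edwards–Walsh modification of cohomological dimension theory [Wa], which uses $K(\mathbb Z,r)$ where we use the suspension of its loop space.

**Theorem 5.2.1.** *Let $X$ be a closed manifold and $f:X\to Y$ a continuous map. The following are equivalent:*

*(a) $f$ is homotopic to a singular $C^1$ map;*

*(b) $f$ is homotopic to a singular Lipschitz map;*

*(c) $f\simeq\pi\circ u$ for a continuous map $u:X\to T(Y)$.*

Proof. Clearly (a) implies (b). Let $T':=(\mathbb R^n\setminus\operatorname{int}B)\cup\Sigma K$. This is an open subset of $T(Y)$, and it deformation retracts radially onto $\Sigma K$.

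Suppose $f$ is singular. Choose a compact submanifold $X'\subseteq f^{-1}(\mathbb R^n)$ of codimension zero whose interior contains $f^{-1}B$. By Lemma 3.1.2 and Proposition 3.2.1, $f|_{\partial X'}$ extends to a map $X'\to T'$. Together with $f$ on the rest of $X$, this defines $u$. The maps $\pi u$ and $f$ differ only on $X'$, where both have values in $\mathbb R^n$, so they are homotopic. Thus (b) implies (c).

Suppose $u$ is given. Choose a compact submanifold $X'\subseteq u^{-1}(T')$ of codimension zero whose interior contains $u^{-1}(\Sigma K)$. A close smooth approximation $f_1$ of $\pi u$ maps $X'$ into $\mathbb R^n$ and misses $0$ outside $\operatorname{int}X'$. On $X'$ it satisfies the hypothesis of Proposition 4.0.1. We obtain a $C^1$ map $f_2\simeq f_1$ that has rank less than $n$ over a neighborhood $O$ of $0$.

Take $F$ from Lemma 2.1.1, for small $\epsilon$. Since $Y$ is connected, there is a diffeomorphism $\psi$, isotopic to the identity, with $F\subseteq\psi(O)$. Take $q$ for the neighborhood $\psi(O)$. Then $q\circ\psi\circ f_2$ is a singular $C^1$ map homotopic to $f$. □

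### 5.3 Uniform Limits

**Theorem 5.3.1.** *Let $f:X\to Y$ be a continuous map between closed manifolds, with $\dim Y=n\geq3$. The following are equivalent:*

*(a) $f$ is a uniform limit of singular $C^1$ maps;*

*(b) $f$ is a uniform limit of singular Lipschitz maps;*

*(c) $f$ is cohomologically singular.*

Proof. Clearly (a) implies (b), and (b) implies (c) by Lemmas 3.1.2 and 3.1.3.

Assume (c), let $\epsilon>0$, and take $F=\{y_j\}$ from Lemma 2.1.1. Choose disjoint coordinate balls $U_j\cong\mathbb R^n$ of diameter less than $\epsilon$, centered at the points $y_j$. Choose compact submanifolds $X_j\subseteq f^{-1}U_j$ of codimension zero whose interiors contain $f^{-1}(y_j)$. The preimage of a sufficiently small ball about $y_j$ lies in $\operatorname{int}X_j$. Hence Proposition 3.2.1 applies, and $f/|f|:\partial X_j\to S^r$ extends to a map $X_j\to\Sigma K$.

A sufficiently close smooth approximation $f_1$ of $f$ still maps $X_j$ into $U_j$, misses $y_j$ outside $\operatorname{int}X_j$, and has homotopic boundary values. Apply Proposition 4.0.1 on every $X_j$. The resulting $C^1$ map $f_2$ is $2\epsilon$-close to $f$, and has rank less than $n$ over a neighborhood $O$ of $F$. With $q$ from Lemma 2.1.1, the map $q\circ f_2$ is singular, $C^1$, and $3\epsilon$-close to $f$. □

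**Remark 5.3.2.** For $n\geq4$ one cannot replace $C^1$ by $C^\infty$ in (a). By Sard's theorem, the essential singular maps of [GHP] are not uniform limits of smooth singular maps; see also [GH].

## 6 Maps between Spheres

### 6.1 Rank-Essential Homotopy Groups

By Theorem 5.1.1, the fillable elements of $\pi_m(S^r)$ form the kernel of
$$\pi_m(S^r)\to\pi_m\big(\Sigma K(\mathbb Z,r-1)\big).$$
So $\pi_m(S^r)$ is rank-essential exactly when this homomorphism is non-zero. The following reformulation is convenient for computations. Put $E=K(\mathbb Z,r)$, and let $j_1,j_2\in\pi_r(E\vee E)$ be the two standard generators.

**Proposition 6.1.1.** *Let $m>r\geq2$. A class $\alpha\in\pi_m(S^r)$ is fillable if and only if $(j_1+j_2)\circ\alpha=0$ in $\pi_m(E\vee E)$.*

Proof. The homotopy fibre of $E\vee E\to E\times E$ is the join $\Omega E*\Omega E\simeq\Sigma K\wedge K$ [Ga]. Form the homotopy pullback of this map along the diagonal $E\to E\times E$. The part over each wedge summand is contractible, and the part over the wedge point is $\Omega E$. So the pullback is $\Sigma K$.

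The induced map $\Sigma K\to E\vee E$ sends the bottom cell to $\pm(j_1+j_2)$, and we orient the suspension so that the sign is positive. For $m>r$ it is an isomorphism on $\pi_m$, because both groups are identified with $\pi_m(\Sigma K\wedge K)$. □

In the identification $\pi_m(E\vee E)\cong\pi_m(\Sigma K\wedge K)$, the Whitehead product $[j_1,j_2]$ corresponds up to sign to the bottom cell
$$b:S^{2r-1}=\Sigma S^{r-1}\wedge S^{r-1}\to\Sigma K\wedge K .$$
Indeed, both generate $\pi_{2r-1}(E\vee E)\cong\pi_{2r}(E\times E,E\vee E)\cong\mathbb Z$. We use Toda's names for homotopy classes [To].

**Theorem 6.1.2.**

*(a) No non-zero element of $\pi_m(S^2)$ is fillable. In particular, $\pi_m(S^2)$ is rank-essential for every $m\geq2$.*

*(b) Let $r<m\leq3r-3$. An element of $\pi_m(S^r)$ fails to be fillable if and only if $m=2r-1$ and its Hopf invariant is non-zero.*

*(c) The torsion class $\nu_4\circ\nu_7\in\pi_{10}(S^4)$ is not fillable.*

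Proof. (a) For $r=2$ we have $\Sigma K=S^2$. The groups $\pi_m(S^2)$ are non-zero for all $m\geq 2$ by [IMW].

(b) Triple Whitehead products in $S^r\vee S^r$ have dimension $3r-2>m$. So Hilton's theorem [Wh, Chapter XI] and the vanishing of $\pi_m(E)$ give
$$(j_1+j_2)\circ\alpha=[j_1,j_2]\circ h(\alpha),$$
where $h(\alpha)\in\pi_m(S^{2r-1})$ is the first Hilton–Hopf invariant. We have to decide whether $b\circ h(\alpha)=0$.

Put $s=m-2r+1$. If $s<0$, then $h(\alpha)=0$. If $s=0$, then $h(\alpha)$ is the Hopf invariant up to sign, and $b$ has infinite order. Let $1\leq s\leq r-2$. By Freudenthal's theorem, $h(\alpha)=\Sigma\beta\wedge\mathrm{id}_{S^{r-1}}$ for some $\beta\in\pi_{r-1+s}(S^{r-1})$. The class $\beta$ becomes trivial in $K$, and so $b\circ h(\alpha)=0$.

(c) The Hopf map $\nu_4$ has Hopf invariant one, so $(j_1+j_2)\circ\nu_4=\pm[j_1,j_2]$. Since $\nu_7$ is a suspension, it suffices to show that $b\circ\nu_7\neq0$.

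Suppose otherwise. Then $b$ extends over the mapping cone $C=S^7\cup_{\nu_7}e^{11}$, in which $\mathrm{Sq}^4$ of the bottom class is non-zero. Let $x$ and $y$ be the mod $2$ fundamental classes of the two factors $K=K(\mathbb Z,3)$. They are annihilated by $\mathrm{Sq}^1$, by $\mathrm{Sq}^4$, and by $\mathrm{Sq}^2\mathrm{Sq}^2=\mathrm{Sq}^3\mathrm{Sq}^1$. The Cartan formula gives
$$\mathrm{Sq}^4(xy)=\mathrm{Sq}^2x\cdot\mathrm{Sq}^2y=\mathrm{Sq}^2(\mathrm{Sq}^2x\cdot y).$$
Suspend this equation and pull it back to $C$. The left side is non-zero. The right side is zero, because $H^9(C;\mathbb Z/2)=0$. This is a contradiction. □

Parts (a) and (c) show that the bound $3r-3$ in (b) is sharp for $r=2$ and $r=4$. Part (b) shows that all of $\pi_6(S^3)$ is fillable. This includes the class $\nu'$, whose Hilton–Hopf invariant is $\eta_5\neq 0$, so that the criterion of [WY] does not apply to it.

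### 6.2 Singular Representatives

Let $Z:=K\cup CS^{n-2}$ be the mapping cone of the bottom cell, and let $\partial:Z\to S^{n-1}$ be the map that collapses $K$. Then $T(S^n)=\Sigma Z$, and $\pi$ is homotopic to $\Sigma\partial$. Theorem 5.2.1 therefore gives the following answer to Guth's question for $k=n$.

**Theorem 6.2.1.** *Let $n\geq3$. The elements of $\pi_m(S^n)$ that contain a $C^1$ map of rank less than $n$ are exactly those in the image of*
$$(\Sigma\partial)_*:\pi_m(\Sigma Z)\to\pi_m(S^n),\qquad Z\simeq K(\mathbb Z,n-2)/S^{n-2}.$$
*The same holds for singular Lipschitz maps.*

**Corollary 6.2.2.** *If $\alpha\in\pi_m(S^n)$ contains a singular map, then its $k$-th James–Hopf invariant $H_k(\alpha)\in\pi_m(S^{k(n-1)+1})$ factors through $\Sigma Z^{\wedge k}$. Stably, it has Adams filtration at least $k$ at every prime.*

Proof. The James–Hopf invariants are natural with respect to suspended maps, so $H_k(\alpha)$ factors through $\Sigma\partial^{\wedge k}$. The space $Z$ is $(n-1)$-connected, so $\partial$ vanishes on reduced mod $p$ homology. Applying $\partial$ to one factor at a time exhibits $\partial^{\wedge k}$ as a composite of $k$ maps with the same property. □

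**Example 6.2.3.**

(a) For $n=3$ we have $T(Y)=Y\setminus\operatorname{int}B$. So every singular map from a closed manifold to a closed connected $3$-manifold is homotopic to a map that omits a point. For $Y=S^3$ it is null-homotopic.

(b) If $\beta\in\pi_{m-1}(S^{n-1})$ is fillable, then its suspension lifts to the mapping cone $\Sigma K\cup CS^{n-1}=\Sigma Z$. The torsion subgroup of $\pi_7(S^4)$ is the suspension of $\pi_6(S^3)$. Hence all twelve torsion classes contain $C^1$ maps of rank at most three. Guth had realized them with arbitrarily small $4$-dilation [Gu, Proposition 1.2]. The remaining classes have non-zero Hopf invariant and contain no singular map, because $\Sigma Z\wedge Z$ is $8$-connected.

(c) Let $n\geq4$ be even and let $p$ be an odd prime. Let $\alpha_1$ generate the $p$-torsion of $\pi_{2n+2p-4}(S^{2n-1})$. The class $[\iota_n,\iota_n]\circ\alpha_1$ has second James–Hopf invariant $\pm2\alpha_1$, which has Adams filtration one at $p$. So each of these spheres has infinitely many torsion classes in which every $C^1$ map has a regular point.

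We close with the limits of the argument. It concerns the bound $\operatorname{rank}<n$ in an $n$-dimensional target. For a smaller bound, the points $p_i$ of Section 3.2 are replaced by polyhedra of positive dimension that intersect one another. We do not know which space then takes the place of $\Sigma K$.
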